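\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\ii}{\mathrm i}\newcommand{\F}{\mathrm F}\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\clip}{clip}

\begin{document}
\title{Efficient Inference for Low-rank Matrix Regression\\ with Unknown Design}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Inference in low-rank matrix regression usually rests on a de-biasing step that uses the distribution of the measurement matrices. For an $m\times m$ matrix of rank $r$, the covariance of that distribution has order $m^4$ entries, far more than can be learned from the order $rm$ observations needed for estimation. We show that it need not be learned. We add imaginary Gaussian noise to the responses and solve the resulting complex least squares equations, which removes the bias of every order at once. This gives, in polynomial time, confidence regions for singular subspaces and confidence intervals for linear forms, with asymptotically exact level and with sizes that attain the Cram\'er--Rao bounds. For any well-conditioned sub-Gaussian design it suffices that $n\gg rm$ and $\lambda_r\gg\sigma\sqrt{m/n}$, where $n$ is the sample size, $\lambda_r$ the smallest nonzero singular value and $\sigma$ the noise level. The condition number of the matrix is unrestricted. The same signal strength suffices for Pauli measurements, phase retrieval and blind deconvolution, with logarithmic factors in $n$. The threshold is sharp. If $\lambda_r$ is a small multiple of $\sigma\sqrt{m/n}$ and the design is unknown, intervals of length $\sigma/\sqrt n$ do not exist for $n\ll m^2$, although they do when the design is known.
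\end{abstract}

\section{Background and motivation}\label{sec:intro}
Let $M$ be an unknown matrix of small rank $r$. In the trace regression model one observes
\begin{equation}\label{eq:model}
y_j=\langle X_j,M\rangle+\sigma w_j,\qquad j=1,\dots,n,
\end{equation}
where the $w_j$ are i.i.d.\ standard normal and independent of the measurement matrices $X_j$. Xia \cite{Xia} asked for confidence regions for the singular subspaces of $M$, with three applications in mind.

\smallskip
\emph{Quantum state tomography.} Here $M$ is a density matrix, the $X_j$ are Pauli observables, and the range of $M$ is spanned by the pure states in the mixture.

\emph{Phase retrieval.} Here $M=xx^*$ and $X_j=a_ja_j^*$. The range of $M$ is the direction of the signal.

\emph{Blind deconvolution.} Here $M=xz^\top$ and $X_j=a_jb_j^\top$. The two singular vectors are the directions of the two signals.
\smallskip

The regions of \cite{Xia} are valid when the $X_j$ have i.i.d.\ standard normal entries and $n\gg(rm)^{3/2}\log n$, where $m$ is the sum of the two dimensions. None of the three applications has such a design. Neither does regression on matrix-valued covariates, whose entries are correlated in an unknown way. The restriction is built into the method, which corrects a first estimate $\tilde M$ by adding $n^{-1}\sum_j(y_j-\langle X_j,\tilde M\rangle)X_j$. For another design this correction must be multiplied by the inverse covariance of $X$, an operator on a space of dimension of order $m^2\gg n$.

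In this article we determine when efficient inference is possible without that operator. Put $\tau=\sigma\sqrt{m/n}$, the order of the noise in operator norm. If $\lambda_r\gg\tau$, one can do as well as an oracle who knows the tangent space of the rank-$r$ matrices at $M$ (Theorem~\ref{thm:main}). This holds at the sample size needed for estimation, for unknown designs, and in all three applications. If $\lambda_r\le c\tau$, an unknown design forces intervals of length $\sigma m/n$ (Theorem~\ref{thm:lower}). Along the way we obtain an estimator with operator norm error $O_P(\tau)$ under a restricted eigenvalue condition on the design (Theorem~\ref{thm:pilot}). The usual analysis under such conditions gives $\sqrt r\,\tau$.

The difficulty is bias. Already in matrix denoising, the leading singular value of a rank-one signal is overestimated by an amount of order $\tau^2/\lambda_r$, which is $\sqrt m\,\tau/\lambda_r$ standard errors. Near the threshold no fixed number of correction terms is enough, and under an unknown design each term involves the design covariance. We never compute these terms. We replace $y$ by $y+\ii\sigma w'$, where $w'$ is simulated noise. The total noise is then a circular complex Gaussian vector, and holomorphic functions of it have the mean value property. Along a complex Brownian path the least squares solution is a martingale. This shows both that the solution exists and that it is nearly linear in every norm.

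Distribution theory for singular subspaces has been developed for principal component analysis \cite{KL}, matrix denoising \cite{BDW,Xia21} and tensor regression with i.i.d.\ Gaussian design \cite{XZZ}. Inference in \eqref{eq:model} for isotropic designs is studied in \cite{CLR,CEGN,CK}. Efficient inference is available when individual entries are observed \cite{CFMY,XY}; see \cite{CHLZ,HG} for related entrywise models. Recent work on the optimal rank dependence of Gauss--Newton methods \cite{WCXY} concerns recovery under Gaussian design. We know of no earlier efficient procedure for \eqref{eq:model} with a general unknown covariance and $n\ll m^2$.

Several ingredients are borrowed. Unbiased estimation of analytic functions of a normal mean goes back to Kolmogorov \cite{Kol}. Its implementation by imaginary noise is due to Stefanski \cite{Ste} and Novick and Stefanski \cite{NS}. Bias reduction to high order in Gaussian shift models is developed in \cite{KZ}, and the small bias of eigenvalues under non-Hermitian noise is exploited in \cite{CCF}. Our curvature index is a high-dimensional relative of the measures of Bates and Watts \cite{BW}. The lower bound adapts to low rank a construction used for sparse regression in \cite{CG,JM}.

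Section~\ref{sec:overview} states the assumptions and the main theorem. Section~\ref{sec:method} describes the procedure and Section~\ref{sec:theory} its linearization. Section~\ref{sec:CI} gives the confidence regions and the lower bound, and Section~\ref{sec:disc} discusses limitations. Sections~\ref{sec:proofs} and~\ref{sec:add} contain the proofs.

\section{Overview of main results}\label{sec:overview}
\subsection{Notations}
We assume that $M$ and the $X_j$ lie in a real vector space $\HH$ of $m\times m$ Hermitian matrices, with $\langle A,B\rangle=\tr(AB)$. It is one of three spaces: the real symmetric matrices, the complex Hermitian matrices, or the dilations
\[
\mathfrak D(A)=\begin{pmatrix}0&A\\A^\top&0\end{pmatrix},\qquad A\in\RR^{m_1\times m_2},\quad m=m_1+m_2 .
\]
The rectangular model is the third case, with $M$ replaced by $\mathfrak D(M)$ and $X_j$ by $\mathfrak D(X_j)/2$. This doubles the rank.

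Let $M$ have rank $r$, smallest nonzero singular value $\lambda_r$, pseudo-inverse $M^+$ and range projector $P$. For dilations, the squared Frobenius distance between range projectors is the joint projection distance of \cite{Xia}. For an orthogonal projector $P'$ put
\[
T(P')=\{W\in\HH:(I-P')W(I-P')=0\}.
\]
The tangent space at $M$ is $T=T(P)$, and its dimension is $d\le2rm$.

Write $\HH_\CC=\HH+\ii\HH$, and for a square matrix $Y$ write $\Re Y=(Y+Y^*)/2$ and $\Im Y=(Y-Y^*)/2\ii$. Put $\cA Y=(\tr X_jY)_{j\le n}$ and $\cA^*\rho=\sum_j\rho_jX_j$. The symbol $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_\F$ the Frobenius norm and $\|\cdot\|_\star$ the nuclear norm. The transpose $^\top$ never conjugates. We write $\fg=g+\ii g'$ for a complex vector with independent standard normal real and imaginary parts, and $z_\alpha$ for the upper normal quantile. The constants $c,C$ depend only on the design constant $\kappa$ below, which is fixed.

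All limits are along arbitrary sequences of models with $m\to\infty$, $r\le m/2$, $\sigma>0$ and
\begin{equation}\label{eq:regime}
n\gg rm,\qquad\lambda_r\gg\tau:=\sigma\sqrt{m/n}.
\end{equation}
Here $a\gg b$ means $a/b\to\infty$.

\subsection{The oracle benchmark}
An oracle who knows $T$ can use linear least squares. Its error is $\sigma W^{\rm or}$, where $W^{\rm or}$ minimizes $\|w-\cA W\|$ over $W\in T$. The derivative of the range projector at $M$ is $\cL W=(I-P)WM^++M^+W(I-P)$. For $B\in\HH$ put
\[
v_B=\EE\big[\langle B,W^{\rm or}\rangle^2\mid\cA\big],\qquad v_P=\EE\big[\|\cL W^{\rm or}\|_\F^2\mid\cA\big].
\]
Then $\sigma^2v_B$ and $\sigma^2v_P$ are the Cram\'er--Rao bounds for $\langle B,M\rangle$ and $P$ in the rank-$r$ model, given the design. For our designs, $v_B\asymp\|B_T\|_\F^2/n$ and $v_P\asymp m\|M^+\|_\F^2/n$, where $B_T$ is the projection of $B$ onto $T$. We call $B$ \emph{aligned} if
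\begin{equation}\label{eq:align}
\|B_T\|_\F\gg\sigma n^{-1/2}\|M^+\|_\F\|B\|_\F .
\end{equation}
Under \eqref{eq:regime} this holds whenever $\|B_T\|_\F\ge c\sqrt{r/m}\,\|B\|_\F$, which is the typical size for a single entry.

\subsection{Inference without knowledge of the design}
\begin{theorem}\label{thm:main}
Assume \eqref{eq:regime}, and let the $X_j$ be i.i.d.\ copies of one of the following.
\begin{enumerate}[(i)]
\item Any $X$ such that $\|\langle X,W\rangle\|_{\psi_2}\le\kappa\|W\|_\F$ and $\EE\langle X,W\rangle^2\ge\|W\|_\F^2/\kappa$ for all $W\in\HH$.
\item $X=\sqrt m\,E$, with $E$ uniform on the $m^2$ Pauli matrices, when $n\gg rm\log^6m$.
\item $X=aa^*$ or $X=\mathfrak D(ab^\top)/2$, when $r\le\kappa$ and $n\gg m\log^2m$. Here $a,b$ are independent centered Gaussian vectors whose covariances have spectra in $[1/\kappa,\kappa]$; $a$ is circular in the complex case.
\end{enumerate}
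Fix $\alpha\in(0,1)$. For a suitable $n_0=o(n)$, the polynomial-time procedure of Sections~\ref{sec:method} and~\ref{sec:CI}, applied to $n_0+n$ observations, returns:
\begin{enumerate}[(a)]
\item a Frobenius ball that contains $P$ with probability tending to $1-\alpha$ and has squared radius $(1+o_P(1))\sigma^2v_P$;
\item for each aligned $B$, an interval that contains $\langle B,M\rangle$ with probability tending to $1-\alpha$ and has half-length $(1+o_P(1))z_{\alpha/2}\sigma\sqrt{v_B}$.
\end{enumerate}
The procedure uses neither the covariance of the design nor the value of $\sigma$, apart from orders of magnitude in the tuning of a pilot estimator.
\end{theorem}

The theorem follows from results under more general conditions, which we now list.

\smallskip\noindent\textbf{(A) Design.} There is a quadratic form $\Sigma$ with $\kappa^{-1}\|W\|_\F^2\le\Sigma(W)\le\kappa\|W\|_\F^2$ for all $W\in\HH$ of rank at most $2r$, such that
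\[
\sup_{{\rm rank}P'\le r}\ \EE\sup_{W\in T(P'),\,\|W\|_\F=1}\big|n^{-1}\|\cA W\|^2-\Sigma(W)\big|\to0,\qquad\EE\|\cA^*w\|\le\kappa\sqrt{mn}.
\]
The $X_j$ may be dependent or deterministic.

\smallskip\noindent\textbf{(P) Pilot.} An estimator $\tilde M\in\HH$ of rank $r$ is available, independent of $(\cA,w)$, with $\|\tilde M-M\|=o_P(\lambda_r)$ and $\|\tilde M-M\|_\F=o_P(\sigma)$.

\smallskip\noindent\textbf{(R) Restricted eigenvalues.} The design is deterministic and, for some $r'\gg r$, $\kappa^{-1}\|W\|_\F^2\le n^{-1}\|\cA W\|^2\le\kappa\|W\|_\F^2$ for all $W\in\HH$ of rank at most $r'$.
\smallskip

Conclusions (a) and (b) hold under (A) and (P). Condition (R) implies (A), and a separate sample satisfying (R) yields a pilot. No condition requires $\kappa$ to be close to one.

\section{Methodology: least squares with imaginary noise}\label{sec:method}
\subsection{Quadratic coordinates}
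Write $\tilde M=\tilde U\tilde\Lambda\tilde U^*$, where $\tilde\Lambda$ is an $r\times r$ diagonal matrix with smallest absolute entry $\tilde\lambda$. Put $\tilde P=\tilde U\tilde U^*$, $\tilde T=T(\tilde P)$ and $F=I-\tilde P/2$. Choose a basis $E_1,\dots,E_d$ of $\tilde T$ for which the vectors $\cA E_k$ are orthonormal. For $\theta\in\CC^d$ put $W_\theta=\sum_k\theta_kE_k$ and
\begin{gather*}
L_\theta=\tilde U+FW_\theta\tilde U\tilde\Lambda^{-1},\qquad R_\theta=\tilde U^*+\tilde\Lambda^{-1}\tilde U^*W_\theta F,\\
M_\theta=L_\theta\tilde\Lambda R_\theta=\tilde M+W_\theta+FW_\theta\tilde M^+W_\theta F,\qquad P_\theta=L_\theta(R_\theta L_\theta)^{-1}R_\theta .
\end{gather*}
These expressions are holomorphic in $\theta$. For small real $\theta$, the matrix $M_\theta$ lies in $\HH$ and has rank $r$ and range projector $P_\theta$.

\begin{lemma}\label{lem:chart}
If $\|M-\tilde M\|\le\tilde\lambda/100$, then $M=M_{\theta_0}$ for some $\theta_0\in\RR^d$ with $\|W_{\theta_0}\|\le4\|M-\tilde M\|$ and $\|W_{\theta_0}\|_\F\le2\|M-\tilde M\|_\F$. The matrix $W_{\theta_0}$ depends only on $M$ and $\tilde M$.
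\end{lemma}

The regression function is exactly quadratic in these coordinates:
\begin{gather*}
\mu(\theta):=\cA M_\theta=\cA\tilde M+D\theta+\tfrac12Q(\theta,\theta),\qquad D^\top D=I,\\
Q(\theta,h)=\cA\big(F(W_\theta\tilde M^+W_h+W_h\tilde M^+W_\theta)F\big).
\end{gather*}
Let $Q_\theta$ be the $n\times d$ matrix of $h\mapsto Q(\theta,h)$, so that $D_\theta=D+Q_\theta$ is the Jacobian of $\mu$. For $\rho\in\CC^n$ let $Q^\rho$ be the symmetric $d\times d$ matrix with $Q^\rho\theta=Q_\theta^\top\rho$. Define a norm and a convex set by
\[
N(\theta)=\max\{\|Q_\theta\|,\ \|W_\theta\|/\tilde\lambda\},\qquad\cK=\{\theta\in\CC^d:N(\theta)\le1/20\}.
\]
The matrix $R_\theta L_\theta$ is invertible on $\cK$.

\subsection{The complex least squares estimator}
Draw $w'\sim\mathcal N(0,I_n)$ independently of everything else. We want to solve
\begin{equation}\label{eq:normal}
D_\theta^\top\big(y+\ii\sigma w'-\mu(\theta)\big)=0 .
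\end{equation}
Since $\sigma$ is unknown, we estimate it by balancing the real and imaginary parts of the residual. For a fitted vector $z=u+\ii v$, with $e=w'/\|w'\|$, let
\begin{equation}\label{eq:s}
s(z)=\|w'\|^{-1}\Big\{e^\top v+\big(\|y-u\|^2-\|v\|^2+(e^\top v)^2\big)_+^{1/2}\Big\}.
\end{equation}
This is the larger root of $\|sw'-v\|=\|y-u\|$, when a root exists. Starting from $\theta^{(0)}=0$, iterate
\begin{equation}\label{eq:iter}
\theta^{(k+1)}=\Pi_\cK\Big[\theta^{(k)}+D_{\theta^{(k)}}^\top\Big(y+\ii\,s\big(\mu(\theta^{(k)})\big)w'-\mu(\theta^{(k)})\Big)\Big],
\end{equation}
where $\Pi_\cK$ is the Euclidean projection, a semidefinite program. Let $\hat\theta$ be the result of $\lceil\log_2n\rceil$ steps, and put $\hat\sigma=s(\mu(\hat\theta))$. This stage has no tuning parameter.

\subsection{The pilot estimator}\label{sec:pilot}
For bounded rank, the truncated nuclear-norm estimator is an adequate pilot. For growing rank its standard error bound has an extra factor $\sqrt r$, which we remove as follows. In this subsection $n,\cA,y,w'$ refer to the pilot sample. Choose $\beta,\beta'$ with
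\begin{equation}\label{eq:tuning}
\tau\ll\beta\ll\beta'\ll\lambda_r,\qquad\sqrt r\,\beta\ll\sigma .
\end{equation}
This is possible under \eqref{eq:regime}. Let $\clip_a$ replace each singular value $x$ of a matrix by $\min(x,a)$. Starting from $s_0=0$ and $\Psi_0=0$, compute
\begin{equation}\label{eq:convex}
Y_{k+1}\in\arg\min_{Y\in\HH_\CC}\ \frac1{2n}\|y+\ii s_kw'-\cA Y\|^2+\beta\|Y\|_\star-{\rm Re}\tr(\Psi_k^*Y).
\end{equation}
For $k\ge1$ we take $s_k=s(\cA Y_k)$ and
\begin{gather*}
\Psi_k=\beta\phi-\delta\Gamma(I-\phi^*\phi)+\Gamma\delta,\qquad\phi=\clip_1(Y_k/\beta'),\qquad\delta=\phi\phi^*-\phi^*\phi,\\
\Gamma=\clip_\beta\big(n^{-1}\cA^*(y+\ii s_kw'-\cA Y_k)\big).
\end{gather*}
The pilot is the best rank-$r$ approximation of $\Re Y_k$ at $k=1+\lceil\log_2n\rceil$. The term $\beta\phi$ cancels the shrinkage, as in the local linear approximation of concave penalties \cite{ZL}. The other two terms turn the Hermitian optimality condition of \eqref{eq:convex} into the holomorphic condition \eqref{eq:normal}.

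\section{Theory: linearization of the complex estimator}\label{sec:theory}
The first result is non-asymptotic and holds for any fixed design and pilot such that $\cA$ is injective on $\tilde T$ and $M=M_{\theta_0}$ with $\theta_0$ real. Define the \emph{curvature index}
\[
\gamma=N(\theta_0)+\sigma\,\EE N(g)+\sigma\,\EE\|Q^w\|,\qquad g\sim\mathcal N(0,I_d).
\]
Write $Z\preceq Z'$ if $\EE\psi(Z)\le\EE\psi(Z')$ for every nonnegative convex function $\psi$.

\begin{theorem}\label{thm:lin}
Suppose that $\eta:=\sqrt\gamma<1/20$. On an extension of the probability space there are random vectors $\check\theta\in\cK$, $\check\rho\in\CC^n$ and $\Delta\in\CC^d$ such that
\begin{equation}\label{eq:dom}
\check\theta-\theta_0\preceq2\sigma\fg,\qquad\check\rho\preceq3\sigma\fg,\qquad\Delta\preceq5\eta\sigma\fg ,
\end{equation}
and $\EE f(\check\theta)=f(\theta_0)$ for every $f$ holomorphic near $\cK$. With probability at least $1-6\eta$, the vector $\check\theta$ solves \eqref{eq:normal} with residual $\check\rho$, both $N(\check\theta)$ and $\|Q^{\check\rho}\|$ are at most $\eta$, and
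\[
\check\theta-\theta_0=\sigma D^\top(w+\ii w')+\Delta .
\]
\end{theorem}

Thus the remainder is of order $\eta$ relative to the Gaussian term in every seminorm. This includes a single linear form, which a bound on $\|\Delta\|$ would not control. The next two statements show that the theorem applies and that \eqref{eq:iter} finds $\check\theta$.

\begin{lemma}\label{lem:gamma}
Assume \eqref{eq:regime}, (A) and (P). There is an event of probability tending to one, depending only on $(\cA,\tilde M)$, on which $\gamma=o(1)$, $\|\theta_0\|=o(\sigma\sqrt n)$, the singular values of $\tilde M$ are within a factor $1+o(1)$ of those of $M$, and
\begin{equation}\label{eq:iso}
cn\|W\|_\F^2\le\|\cA W\|^2\le Cn\|W\|_\F^2\qquad(W\in T\cup\tilde T).
\end{equation}
\end{lemma}

\begin{proposition}\label{prop:alg}
Under \eqref{eq:regime}, (A) and (P), $\|\hat\theta-\check\theta\|=o_P(\sigma)$ and $\hat\sigma/\sigma\to1$ in probability.
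\end{proposition}

Theorem~\ref{thm:lin}, in coordinates centered at $M$ itself, also gives the accuracy of the pilot.

\begin{theorem}\label{thm:pilot}
Under \eqref{eq:regime}, (R) and \eqref{eq:tuning}, the estimator of Section~\ref{sec:pilot} satisfies
\[
\|\tilde M-M\|=O_P(\sigma\sqrt{m/n}),\qquad\|\tilde M-M\|_\F=O_P(\sigma\sqrt{rm/n}).
\]
\end{theorem}

\section{Data-dependent confidence regions}\label{sec:CI}
The main obstacle in \cite{Xia} is that the projection distance has a mean about $\sqrt m$ times its standard deviation, so the mean must be estimated very precisely. Here the centering is automatic. Put $\hat P=P_{\hat\theta}$. The function $\tr(P_\theta-P)^2$ is holomorphic and vanishes at $\theta_0$, and its real part at $\hat\theta$ is $\|\Re\hat P-P\|_\F^2-\|\Im\hat P\|_\F^2$. Let $\tilde\cL$ be the map $\cL$ built from $\tilde M$, and let $S$ be the $d\times d$ matrix with entries $S_{kl}=\langle\tilde\cL E_k,\tilde\cL E_l\rangle$.

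\begin{theorem}\label{thm:sub}
Under \eqref{eq:regime}, (A) and (P),
\[
\frac{\|\Re\hat P-P\|_\F^2-\|\Im\hat P\|_\F^2}{2\hat\sigma^2\|S\|_\F}\ \stackrel{\rm d}{\longrightarrow}\ \mathcal N(0,1).
\]
Hence the region
\[
{\rm CR}_\alpha=\big\{P':\|P'-\Re\hat P\|_\F^2\le\|\Im\hat P\|_\F^2+2z_\alpha\hat\sigma^2\|S\|_\F\big\}
\]
contains $P$ with probability tending to $1-\alpha$. Its squared radius is $(1+o_P(1))\sigma^2v_P$.
\end{theorem}

\begin{theorem}\label{thm:form}
Assume \eqref{eq:regime}, (A) and (P). Let $B$ be aligned and put $f(\theta)=\tr(BM_\theta)$. Then
\[
\frac{{\rm Re}f(\hat\theta)-\langle B,M\rangle}{\hat\sigma\|\nabla f(\hat\theta)\|}\ \stackrel{\rm d}{\longrightarrow}\ \mathcal N(0,1),\qquad\hat\sigma^2\|\nabla f(\hat\theta)\|^2=(1+o_P(1))\sigma^2v_B .
\]
\end{theorem}

The signal condition in \eqref{eq:regime} cannot be dropped, even for the best aligned form and a design close to isotropic.

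\begin{theorem}\label{thm:lower}
Let $n\ge p\ge2$ and let $\sigma$ be known. Consider all rectangular $p\times p$ models in which
\begin{itemize}
\item the ${\rm vec}(X_j)$ are i.i.d.\ $\mathcal N(0,\Sigma)$ with $\|\Sigma-I\|\le\frac1{10}\sqrt{p/n}$;
\item $M$ has rank two, has $e_1$ as a left and right singular vector, and has second singular value at least $\frac\sigma{15}\sqrt{p/n}$.
\end{itemize}
Suppose an interval covers $M_{11}$ with probability at least $3/4$ in all these models. Then in one of them its length is at least $\sigma p/(100n)$ with probability at least $1/4$.
\end{theorem}

\begin{remark}\rm
Let $p\ll n\ll p^2$, so that $\sigma p/n\gg\sigma/\sqrt n$. If the constant $1/15$ is replaced by any sequence tending to infinity, Theorem~\ref{thm:main} gives length $O_P(\sigma/\sqrt n)$. If instead $\Sigma=I$ is known, the de-biased entry of \cite{Xia} gives that length with no condition on the singular values: given the first estimate, it is an average of $n$ i.i.d.\ unbiased terms of variance $O_P(\sigma^2)$. So an unknown design costs a factor of at least $p/\sqrt n$ below the threshold, and nothing to first order above it.
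\end{remark}

\section{Discussion}\label{sec:disc}
As in \cite{Xia}, the noise is Gaussian with constant variance and the rank is given. Gaussianity is essential to our proofs, so counting noise in tomography or phase retrieval is not covered. The choices of $n_0$, $\beta$ and $\beta'$ need rough information on the orders of $\sigma$ and $\lambda_r$. We treat convex programs as solved exactly; since both iterations contract, small errors in their solutions do not accumulate. We have not tried to optimize the logarithms in cases (ii) and (iii). Theorem~\ref{thm:lower} locates the threshold, but we do not determine the optimal interval length below it.

\section{Proofs}\label{sec:proofs}
\subsection{Proof of Theorem~\ref{thm:lin}}
We use a classical comparison principle; compare \cite{Haj}.

\begin{lemma}\label{lem:cx}
Let $b_t,b'_t$ be independent standard Brownian motions in $\RR^n$, and let $H_t$ be a predictable complex matrix with $\|H_t\|\le a$. Then $\int_0^1H_t\,d(b_t+\ii b'_t)\preceq a\fg$.
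\end{lemma}
\begin{proof}
Regard $H_t$ as a real matrix, which has the same norm, and call the integral $Z$. Let $Z'=\int_0^1(a^2I-H_tH_t^\top)^{1/2}db''_t$ for an independent Brownian motion $b''$. By L\'evy's characterization, $Z+Z'$ has the law of $a\fg$. Since $\EE[Z'\mid b,b']=0$, Jensen's inequality applies.
\end{proof}

\paragraph{Step 1: a holomorphic branch.}
Let $\theta,\theta'\in\cK$ and $z\in\CC^n$. Put $\rho=z-\mu(\theta)$ and suppose that $D_\theta^\top\rho=0$. As $\mu$ is quadratic, $\mu(\theta')-\mu(\theta)=D_{(\theta+\theta')/2}(\theta'-\theta)$ and $D_{\theta'}^\top\rho=Q^\rho(\theta'-\theta)$. Hence
\begin{equation}\label{eq:secant}
D_{\theta'}^\top\big(z-\mu(\theta')\big)=-\big(D_{\theta'}^\top D_{(\theta+\theta')/2}-Q^\rho\big)(\theta'-\theta).
\end{equation}
If $\|Q^\rho\|\le1/20$, the matrix in parentheses is within $3/20+1/400<1/6$ of the identity.

Let $\mathcal U$ be the set of $\zeta\in\CC^n$ for which some $\theta$, with $\rho=\mu(\theta_0)+\zeta-\mu(\theta)$, satisfies
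\[
D_\theta^\top\rho=0,\qquad\nu:=\max\{N(\theta),\|Q^\rho\|\}<1/20 .
\]
By \eqref{eq:secant} this $\theta$ is unique. By the implicit function theorem, $\mathcal U$ is open and $\theta,\rho$ are holomorphic in $\zeta$, with derivatives
\[
J=H^{-1}D_\theta^\top\quad\text{and}\quad I-D_\theta J,\qquad\text{where }H=D_\theta^\top D_\theta-Q^\rho .
\]
We have $\|H-I\|\le3\nu+\nu^2$, $\|H^{-1}\|\le6/5$ and $J-D^\top=H^{-1}(Q_\theta^\top+(I-H)D^\top)$. Therefore
\begin{equation}\label{eq:J}
\|J\|\le2,\qquad\|I-D_\theta J\|\le3,\qquad\|J-D^\top\|\le5\nu .
\end{equation}
The set $\{\zeta\in\mathcal U:\nu(\zeta)\le\eta\}$ is closed in $\CC^n$, because $\{N\le\eta\}$ is compact. At $\zeta=0$ we have $\theta=\theta_0$, $\rho=0$ and $\nu\le\gamma<\eta$.

\paragraph{Step 2: the martingale.}
Write $(w,w')=(b_1,b'_1)$ for Brownian motions as in Lemma~\ref{lem:cx}, and put $\zeta_t=\sigma(b_t+\ii b'_t)$. Let $t_*$ be the minimum of $1$ and the first time at which $\nu(\zeta_t)=\eta$. By Step 1 the path stays in $\mathcal U$ up to time $t_*$. Let $\theta_t$, $\rho_t$ and $u_t$ be the values of $\theta(\zeta)$, $\rho(\zeta)$ and $D^\top\zeta$ at $\zeta_{t\wedge t_*}$.

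All complex brackets $\langle\zeta_j,\zeta_k\rangle_t$ vanish, so It\^o's formula for a holomorphic function has no second-order term. Thus $d\theta_t=J\,d\zeta_t$ and $d\rho_t=(I-D_\theta J)\,d\zeta_t$ up to $t_*$. By \eqref{eq:J} and Lemma~\ref{lem:cx}, for every $t\le1$,
\begin{equation}\label{eq:domt}
\theta_t-\theta_0\preceq2\sigma\fg,\qquad\rho_t\preceq3\sigma\fg,\qquad\theta_t-\theta_0-u_t\preceq5\eta\sigma\fg .
\end{equation}
Take $\check\theta=\theta_1$, $\check\rho=\rho_1$ and $\Delta=\theta_1-\theta_0-u_1$. For holomorphic $f$, the process $f(\theta_t)$ is a bounded martingale, so $\EE f(\check\theta)=f(\theta_0)$. Finally, \eqref{eq:domt} gives
\[
\EE\nu(\zeta_{t_*})\le N(\theta_0)+4\sigma\EE N(g)+6\sigma\EE\|Q^w\|\le6\eta^2 .
\]
By Markov's inequality, $\nu(\zeta_{t_*})<\eta$ with probability at least $1-6\eta$. On this event $t_*=1$ and the remaining claims hold.\qed

\medskip
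We record two consequences. Let $f$ be holomorphic near $\cK$ and let $f_0$ be a polynomial with $f_0(0)=0$. Up to $t_*$, the differential of $f(\theta_t)-f_0(u_t)$ is
\[
\big[\nabla f(\theta_t)^\top(J-D^\top)+(\nabla f(\theta_t)-\nabla f_0(u_t))^\top D^\top\big]d\zeta_t .
\]
The It\^o isometry therefore gives
\begin{equation}\label{eq:ito}
\EE|f(\check\theta)-f(\theta_0)-f_0(u_1)|^2\le C\sigma^2\sup_{t\le1}\EE\Big[\eta^2\|\nabla f(\theta_t)\|^2+\|\nabla f(\theta_t)-\nabla f_0(u_t)\|^2\Big].
\end{equation}
Also $d(\rho_t^\top\rho_t)=2\rho_t^\top d\zeta_t$ up to $t_*$, because $D_\theta^\top\rho=0$. Hence
\begin{equation}\label{eq:rss}
\EE|\check\rho^\top\check\rho|^2\le C\sigma^4n .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:gamma}}
Condition on $\tilde M$. Assumption (A) gives \eqref{eq:iso}. Weyl's inequality, Lemma~\ref{lem:chart} and (P) then give the claims on the singular values and on $\|\theta_0\|=\|\cA W_{\theta_0}\|$.

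For $W\in\tilde T$ let $P_W$ be the projector onto the range of $FW\tilde U$. Let $k(W)$ be the operator norm of $n^{-1/2}\cA$ on $T(P_W)$. If $W$ is independent of the design, (A) gives $\EE[k(W)^2\mid W]\le C$.

For real $\theta,h$, the matrix inside $\cA$ in the definition of $Q(\theta,h)$ lies in $T(P_{W_\theta})$. Its Frobenius norm is at most $2\|W_\theta\|\|W_h\|_\F/\tilde\lambda$. By \eqref{eq:iso},
\[
N(\theta)\le C(1+k(W_\theta))\|W_\theta\|/\tilde\lambda .
\]
As $W_{\theta_0}$ is independent of the design, $N(\theta_0)=O_P(\|M-\tilde M\|/\lambda_r)=o_P(1)$.

Given the design, $W_g$ is Gaussian in $\tilde T$ with covariance at most $C/n$ times the identity. Let $Z$ be a standard Gaussian element of $\tilde T$, independent of the design. A net argument gives $\EE\|Z\|^2\le Cm$. Since $N$ is a norm, Jensen's inequality yields
\begin{equation}\label{eq:Wg}
\EE_g\|W_g\|^2\le Cm/n,\qquad\EE_gN(g)\le\frac{C}{\sqrt n\,\tilde\lambda}\,\EE_Z\big[(1+k(Z))\|Z\|\big]=O_P\Big(\frac{\sqrt{m/n}}{\lambda_r}\Big).
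\end{equation}
Lastly, for real $h$,
\[
|h^\top Q^wh|=2|\langle\cA^*w,FW_h\tilde M^+W_hF\rangle|\le2\|\cA^*w\|\|W_h\|_\F^2/\tilde\lambda .
\]
Thus $\sigma\EE_w\|Q^w\|=O_P(\tau/\lambda_r)$ by (A), and $\gamma=o_P(1)$.\qed

\medskip
In the next three proofs we condition on a design and pilot in the event of Lemma~\ref{lem:gamma}. We put $g=D^\top w$ and $g'=D^\top w'$, which are independent standard normal vectors. By \eqref{eq:iso}, $\|W_h\|_\F\le Cn^{-1/2}\|h\|$ for all complex $h$. By \eqref{eq:domt} and \eqref{eq:Wg},
\begin{equation}\label{eq:op}
\EE\|W_{\theta_t-\theta_0}\|^2\le C\tau^2 .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:alg}}
Put $\check z=\mu(\check\theta)=\check u+\ii\check v$. We first show that, with probability tending to one,
\begin{equation}\label{eq:slip}
|s(z)-\sigma|\le\frac{4\|z-\check z\|+O_P(\sigma)}{\sqrt n}\qquad\text{whenever }\|z-\check z\|\le\sigma\sqrt n/8,
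\end{equation}
where the $O_P$ term does not depend on $z$.

By \eqref{eq:dom}, $\|\check z-\mu(\theta_0)\|=O_P(\sigma\sqrt d)=o_P(\sigma\sqrt n)$. So $\|y-u\|\ge2\|v\|$ on the stated ball. The function $\sqrt{a^2-b^2}$ has partial derivatives at most $2/\sqrt3$ and $1/\sqrt3$ in absolute value on $\{a\ge2b\ge0\}$. Hence $\|w'\|s(\cdot)$ is $3$-Lipschitz on the ball. At its center, \eqref{eq:s} gives
\[
\big(s(\check z)\|w'\|-e^\top\check v\big)^2-\big(\sigma\|w'\|-e^\top\check v\big)^2=\|y-\check u\|^2-\|\sigma w'-\check v\|^2={\rm Re}\,\check\rho^\top\check\rho .
\]
The right side is $O_P(\sigma^2\sqrt n)$ by \eqref{eq:rss}. The first bracket is nonnegative and the second is $(1+o_P(1))\sigma\sqrt n$. So $|s(\check z)-\sigma|\|w'\|=O_P(\sigma)$, which proves \eqref{eq:slip}.

Now let $h_k=\theta^{(k)}-\check\theta$, so that $\|h_0\|=o_P(\sigma\sqrt n)$. Suppose that $\|h_k\|\le\sigma\sqrt n/10$. The projection $\Pi_\cK$ is non-expansive and fixes $\check\theta$, so \eqref{eq:secant} gives
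\[
\|h_{k+1}\|\le\tfrac16\|h_k\|+\big|s(\mu(\theta^{(k)}))-\sigma\big|\,\|D_{\theta^{(k)}}^\top w'\| .
\]
Here
\[
\|D_{\theta^{(k)}}^\top w'\|\le\|D_{\theta_0}^\top w'\|+\|Q^{w'}\|\big(\|h_k\|+\|\check\theta-\theta_0\|\big)=o_P(\sqrt n),
\]
because $d=o(n)$ and $\sigma\|Q^{w'}\|=o_P(1)$. With \eqref{eq:slip} and $\|\mu(\theta^{(k)})-\check z\|\le1.05\|h_k\|$, we obtain $\|h_{k+1}\|\le\frac12\|h_k\|+o_P(\sigma)$, where the last term does not depend on $k$. By induction the iterates stay in the ball, and after $\lceil\log_2n\rceil$ steps $\|h_k\|=o_P(\sigma)$. The claim on $\hat\sigma$ follows from \eqref{eq:slip}.\qed

\subsection{Proof of Theorem~\ref{thm:form}}
The derivative $\dot M$ of $\theta\mapsto M_\theta$ at $\theta_0$ maps $\RR^d$ into $T$. It is bijective because $\cA\dot M=D_{\theta_0}$ is injective. Hence
\begin{equation}\label{eq:oracle}
W^{\rm or}=\dot Mh,\qquad h\sim\mathcal N\big(0,(D_{\theta_0}^\top D_{\theta_0})^{-1}\big),\qquad D_{\theta_0}^\top D_{\theta_0}=I+O(\eta).
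\end{equation}
With $a=\nabla f(\theta_0)$, this gives $\|a\|^2=(1+O(\eta))v_B$. By \eqref{eq:iso}, $v_B\asymp\|B_T\|_\F^2/n$.

The function $f$ is quadratic; call its Hessian $H_f$. The bilinear form $(W,W')\mapsto\tr(FBFW\tilde M^+W')$ on $\CC^{m\times m}$ has Hilbert--Schmidt norm $\|FBF\|_\F\|\tilde M^+\|_\F$. Restricting it to $\tilde T$ and using \eqref{eq:iso} gives $\|H_f\|_\F\le C\|B\|_\F\|M^+\|_\F/n$. So \eqref{eq:align} implies $\sigma\|H_f\|_\F=o(\|a\|)$.

By \eqref{eq:domt}, $\EE\|\nabla f(\theta_t)-a\|^2\le8\sigma^2\|H_f\|_\F^2=o(\|a\|^2)$. Apply \eqref{eq:ito} with $f_0(u)=a^\top u$ to get
\[
f(\check\theta)-\langle B,M\rangle=\sigma a^\top(g+\ii g')+o_P(\sigma\|a\|).
\]
By Proposition~\ref{prop:alg}, $\nabla f=a+o_P(\|a\|)$ on the segment from $\check\theta$ to $\hat\theta$. So $f(\hat\theta)-f(\check\theta)=o_P(\sigma\|a\|)$ and $\|\nabla f(\hat\theta)\|/\|a\|\to1$. Taking real parts finishes the proof.\qed

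\subsection{Proof of Theorem~\ref{thm:sub}}
\paragraph{Step 1: the spectrum of $S$.}
The form $\|\tilde\cL W\|_\F^2$ on $\tilde T$ has nonzero eigenvalues $\tilde\Lambda_{kk}^{-2}$. Each occurs $m-r$ times in the real symmetric case and $2(m-r)$ times in the complex case. For dilations it occurs $m-r$ times for each pair $\pm\tilde\Lambda_{kk}$. By \eqref{eq:iso},
\begin{equation}\label{eq:S}
\|S\|\asymp\frac1{n\tilde\lambda^2},\qquad\|S\|_\F\asymp\frac{\sqrt m}n\|\tilde\Lambda^{-2}\|_\F,\qquad\tr S\asymp\frac mn\|\tilde\Lambda^{-1}\|_\F^2 .
\end{equation}

\paragraph{Step 2: the gradient of the loss.}
Fix $\theta\in\cK$ and put $\nu=\max\{N(\theta),N(\theta_0)\}$. Write $L,R$ for $L_\theta,R_\theta$ and $L_0,R_0$ for their values at $\theta_0$. In the direction $h$ we have $dL=FW_h\tilde U\tilde\Lambda^{-1}$, $dR=\tilde\Lambda^{-1}\tilde U^*W_hF$ and
\begin{equation}\label{eq:dP}
dP_\theta=(I-P_\theta)\,dL\,(RL)^{-1}R+L(RL)^{-1}dR\,(I-P_\theta).
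\end{equation}
Let $\ell(\theta)=\tr(P_\theta-P)^2=2r-2\tr(P_\theta P)$. Insert $P=L_0(R_0L_0)^{-1}R_0$ and use $R(I-P_\theta)=0$ and $(I-P_\theta)L=0$. This gives
\[
d\ell=2\tr\big[C_1(R-R_0)(I-P_\theta)\,dL\big]+2\tr\big[dR\,(I-P_\theta)(L-L_0)C_2\big],
\]
where $C_1=(RL)^{-1}RL_0(R_0L_0)^{-1}$ and $C_2=(R_0L_0)^{-1}R_0L(RL)^{-1}$. With $V=W_{\theta-\theta_0}$, the first trace equals
\[
\tr\big[\tilde\Lambda^{-1}C_1\tilde\Lambda^{-1}\,\tilde U^*V\,F(I-P_\theta)F\,W_h\tilde U\big],
\]
and the second is its mirror image.

In operator norm, $C_1$ and $C_2$ equal $I+O(\nu)$, and $F(I-P_\theta)F=I-\tilde P+O(\nu)$. Replacing these three matrices by their leading terms turns $d\ell$ into $2h^\top S(\theta-\theta_0)$. H\"older's inequality for Schatten norms gives $\|\tilde\Lambda^{-1}A\tilde\Lambda^{-1}\|_\F\le\|A\|\|\tilde\Lambda^{-2}\|_\F$ for any $A$. With \eqref{eq:S} we obtain
\begin{equation}\label{eq:grad}
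\|\nabla\ell(\theta)\|\le C\sqrt{\tfrac nm}\,\|S\|_\F\|V\|,\qquad\|\nabla\ell(\theta)-2S(\theta-\theta_0)\|\le C\nu\sqrt{\tfrac nm}\,\|S\|_\F\|V\| .
\end{equation}

\paragraph{Step 3: normal approximation.}
At $\theta=\theta_t$ we have $\nu\le\eta$. So \eqref{eq:grad}, \eqref{eq:op} and the last relation in \eqref{eq:domt} give
\[
\EE\|\nabla\ell(\theta_t)\|^2\le C\sigma^2\|S\|_\F^2,\qquad\EE\|\nabla\ell(\theta_t)-2Su_t\|^2\le C\eta^2\sigma^2\|S\|_\F^2 .
\]
Apply \eqref{eq:ito} with $f=\ell$ and $f_0(u)=u^\top Su$. Since $\ell(\theta_0)=0$,
\[
{\rm Re}\,\ell(\check\theta)=\sigma^2(g^\top Sg-g'^\top Sg')+o_P(\sigma^2\|S\|_\F).
\]
By \eqref{eq:grad} and \eqref{eq:op}, $\|\nabla\ell\|=O_P(\sigma\|S\|_\F)$ on the segment from $\check\theta$ to $\hat\theta$. By Proposition~\ref{prop:alg}, the same expansion therefore holds for $\ell(\hat\theta)$. The variable $g^\top Sg-g'^\top Sg'$ is centered with variance $4\|S\|_\F^2$. It is asymptotically normal by Lyapunov's theorem, since $\|S\|/\|S\|_\F\le Cm^{-1/2}$.

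\paragraph{Step 4: the radius.}
By \eqref{eq:dP}, $\|dP_\theta-\tilde\cL W_h\|_\F\le CN(\theta)\|W_h\|\|\tilde\Lambda^{-1}\|_\F$ on $\cK$. Integrate from $\theta_0$ to $\check\theta$ and then to $\hat\theta$. Using \eqref{eq:op}, \eqref{eq:S}, Proposition~\ref{prop:alg} and $\EE\|\tilde\cL W_\Delta\|_\F^2\le50\eta^2\sigma^2\tr S$, we find
\[
\big\|\hat P-P-\sigma\tilde\cL W_{g+\ii g'}\big\|_\F=o_P(\sigma\sqrt{\tr S}).
\]
Since $\|S\|_\F=o(\tr S)$, both $\|\Im\hat P\|_\F^2$ and the squared radius equal $(1+o_P(1))\sigma^2\tr S$. At $\theta_0$ we have $dP_\theta=\cL\dot Mh$. The same bound on $dP_\theta$, with \eqref{eq:oracle} and \eqref{eq:Wg}, gives $v_P=(1+O(\eta))\tr S$.\qed

\subsection{Proof of Theorem~\ref{thm:pilot}}
Put $[V]=\|V\|_\F+r^{-1/2}\|V\|_\star$. Split $\Re V$ and $\Im V$ into blocks of $r'$ eigenvalues of decreasing modulus; we may take $r'$ even. The Frobenius norms of all blocks but the first sum to at most $\|V\|_\star/\sqrt{r'}$. So (R) gives
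\begin{equation}\label{eq:RE}
c\|V\|_\F-o(1)r^{-1/2}\|V\|_\star\le n^{-1/2}\|\cA V\|\le C[V]\qquad(V\in\HH_\CC).
\end{equation}
The upper bound holds for every complex $V$, because projection onto $\HH_\CC$ increases neither norm and does not change $\cA V$.

\paragraph{Step 1: the target.}
Condition (R) implies (A), by Lemma~\ref{lem:designs} below. Apply Lemma~\ref{lem:gamma} and Theorem~\ref{thm:lin} in coordinates centered at $M$; these coordinates are used only in the analysis. Put $\check M=M_{\check\theta}$ and $\check\Gamma=n^{-1}\cA^*\check\rho$. By \eqref{eq:dom} and \eqref{eq:op}, both $\|\check M-M\|$ and $\|\check\Gamma\|$ are $O_P(\tau)$. With probability tending to one, $\check M$ has rank $r$, its nonzero singular values exceed $\beta'$, and
\[
\|\check\Gamma\|\le\beta/4,\qquad\sigma\|\cA^*w'\|/n\le\beta/4 .
\]
Also \eqref{eq:slip} holds with $\check z=\cA\check M$.

The matrices of rank $r$ in $\HH_\CC$ form a complex manifold of dimension $d$. Its normal space at $\check M$ for the bilinear form $\tr(AB)$ is $\{G\in\HH_\CC:G\check M=\check MG=0\}$. Since $D_{\check\theta}$ is injective, \eqref{eq:normal} says that $\check\Gamma$ lies in this normal space.

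Define $\check\phi,\check\delta,\check\Psi$ from $\check M$ and $\check\Gamma$ as in Section~\ref{sec:pilot}. Then $q=\check\phi\check\phi^*$ and $p=\check\phi^*\check\phi$ are the left and right singular projectors of $\check M$. We have $p\check\Gamma=\check\Gamma q=0$, and hence
\begin{equation}\label{eq:cert}
\check\Gamma+\check\Psi=\beta\check\phi+(I-q)\check\Gamma(I-p).
\end{equation}
Both $p$ and $q$ are within $\|\check M-M\|/\lambda_r$ of $P$. So $\check\delta=q-p$ has rank at most $2r$ and norm $o_P(1)$.

\paragraph{Step 2: one convex program.}
Put
\[
G_k=\ii(s_k-\sigma)\cA^*w'/n,\qquad e_k=\|\Psi_k-\check\Psi\|_\F+\sqrt{2r}\|G_k\| .
\]
Suppose that $\|G_k\|\le\beta/4$ and $e_k\le2\sqrt r\beta$. Let $\check M+V$ be any point at which the objective in \eqref{eq:convex} is no larger than at $\check M$, and put $V_\perp=(I-q)V(I-p)$. We have
\[
\|\check M+V\|_\star\ge\|\check M\|_\star+{\rm Re}\tr(\check\phi^*V)+\|V_\perp\|_\star,\qquad\|V\|_\star\le\|V_\perp\|_\star+\sqrt{2r}\|V\|_\F .
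\]
Expanding the objective and using \eqref{eq:cert} gives
\[
\frac1{2n}\|\cA V\|^2+\frac\beta2\|V_\perp\|_\star\le e_k\|V\|_\F .
\]
It follows that $\|V\|_\star\le6\sqrt r\|V\|_\F$, and then \eqref{eq:RE} gives $[V]\le Ce_k$. So a minimizer exists, and $[Y_{k+1}-\check M]\le Ce_k$. The two suppositions hold for $k=0$, so $[Y_1-\check M]\le2C\sqrt r\beta$.

\paragraph{Step 3: contraction.}
Let $k\ge1$ and suppose that $x_k:=[Y_k-\check M]\le2C\sqrt r\beta$, which is $o(\sigma)$. By \eqref{eq:RE} and \eqref{eq:slip}, $|s_k-\sigma|\le O_P(1)(x_k+\sigma/\sqrt n)$. Hence $\|G_k\|=o_P(\tau)$ and, since $rm=o(n)$,
\[
\sqrt r\|G_k\|\le o_P(1)(x_k+\sigma/\sqrt n).
\]
Clipping is a Euclidean projection, so $\|\phi-\check\phi\|_\F\le x_k/\beta'$. Let $\|\cdot\|_{(2r)}$ be the Euclidean norm of the $2r$ largest singular values. As $\|\Gamma\|\le\beta$ and $\|\phi\|\le1$, changing one factor at a time gives
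\[
\|\Psi_k-\check\Psi\|_\F\le C(\beta/\beta')x_k+2\|\check\delta\|\,\|\Gamma-\check\Gamma\|_{(2r)} .
\]
Before clipping, $\Gamma$ equals $\check\Gamma+\Xi$ with $\Xi=G_k-n^{-1}\cA^*\cA(Y_k-\check M)$. By Weyl's inequality, the singular values of the part removed by clipping are at most those of $\Xi$. By duality and \eqref{eq:RE},
\[
\|\Gamma-\check\Gamma\|_{(2r)}\le2\|\Xi\|_{(2r)}\le2\sqrt{2r}\|G_k\|+Cx_k .
\]
Thus $e_k\le o_P(1)(x_k+\sigma/\sqrt n)$, with a factor that does not depend on $k$. Step 2 applies and gives $x_{k+1}\le\frac12x_k+o_P(\sigma/\sqrt n)$, which closes the induction.

At the last step $x_k=o_P(\sigma/\sqrt n)$, so $\|\Re Y_k-M\|=O_P(\tau)$. Truncation to rank $r$ at most doubles this error. The difference $\tilde M-M$ has rank at most $2r$, which gives the Frobenius bound.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
Choose $n_0=o(n)$ such that \eqref{eq:regime}, and the sample size conditions in (ii) and (iii), still hold with $n_0$ in place of $n$.

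In cases (i) and (ii), condition on the designs of both samples. By Lemma~\ref{lem:designs} they satisfy (R), and hence (A), with probability tending to one. Theorem~\ref{thm:pilot} gives (P). In case (iii), Lemma~\ref{lem:designs} gives (A) and (P) directly. Theorems~\ref{thm:sub} and~\ref{thm:form} now give (a) and (b).

By \eqref{eq:iso} for both samples, counting the pilot observations in the oracle's sample would change $v_B$ and $v_P$ only by a factor $1+O_P(n_0/n)$.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}
Put $q=p-1$ and $\rho^2=q/(100n)$. Let $x=X_{11}$ and let $Z$ be the lower right $q\times q$ block of $X$. The other entries of $X$ are independent standard normal throughout. Set $y=ax+\sigma_1\epsilon$, where $\sigma_1^2=\sigma^2(1-\rho^2)/(1-2\rho^2)$ and $a$ is a large constant.

Under the reference law $\PP_0$, the vector $(x,\epsilon,Z)$ is standard normal. For $u,v\in\{\pm q^{-1/2}\}^q$ put $\Theta=uv^\top$. Let $\PP_{\pm,\Theta}$ be the centered Gaussian law whose covariance differs from the identity only through
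\[
{\rm Cov}(Z,x)=\pm\rho\Theta,\qquad{\rm Cov}(Z,\epsilon)=\rho\Theta .
\]
Regressing $\epsilon$ on $(x,\langle Z,\Theta\rangle)$ shows that \eqref{eq:model} holds with noise variance $\sigma^2$, with $\|\Sigma-I\|=\rho$, and with the block diagonal matrix
\[
M={\rm diag}\Big(a\mp\frac{\sigma_1\rho^2}{1-\rho^2},\ \frac{\sigma_1\rho}{1-\rho^2}\,\Theta\Big).
\]
All these models belong to the class. The two values of $M_{11}$ differ by at least $2\sigma\rho^2\ge\sigma p/(100n)$.

Let $\PP_\pm$ be the law of $n$ observations, averaged over uniform $(u,v)$. For covariances $I+E$ and $I+E'$ near $I$, the two likelihood ratios against $\mathcal N(0,I)$ have inner product $\det(I-EE')^{-1/2}$. Here this equals $(1-2\rho^2\tr(\Theta^\top\Theta'))^{-1}$. Write $q\tr(\Theta^\top\Theta')=\xi\xi'$, where $\xi,\xi'$ are independent normalized Rademacher sums. Then
\[
1+\chi^2(\PP_\pm,\PP_0)\le\EE e^{|\xi\xi'|/25}\le\big(\EE e^{\xi^2/50}\big)^2\le25/24 .
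\]
So the total variation distance between $\PP_+$ and $\PP_-$ is at most $24^{-1/2}<1/4$. Under $\PP_+$ the interval therefore contains both values of $M_{11}$ with probability at least $1/4$. The same is then true under some $\PP_{+,\Theta}$.\qed

\section{Proof of additional lemmas}\label{sec:add}
\subsection{Proof of Lemma~\ref{lem:chart}}
Put $e=\|M-\tilde M\|$ and $\Pi V=V-(I-\tilde P)V(I-\tilde P)$. The map
\[
W\mapsto\Pi\big(M-\tilde M-FW\tilde M^+WF\big)
\]
sends $\{W\in\tilde T:\|W\|\le4e\}$ into itself. It is a contraction in operator norm, with constant $16e/\tilde\lambda$. Its fixed point $W_{\theta_0}$ satisfies $\|W_{\theta_0}\|_\F\le\|M-\tilde M\|_\F+(4e/\tilde\lambda)\|W_{\theta_0}\|_\F$.

The matrices $M_{\theta_0}$ and $M$ have the same image under $\Pi$. Both have rank at most $r$, and their common block $\tilde U^*M\tilde U$ is invertible. Both Schur complements therefore vanish, so $M_{\theta_0}=M$.\qed

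\subsection{Verification of the design conditions}
\begin{lemma}\label{lem:designs}
Assume \eqref{eq:regime}. The following hold after enlarging $\kappa$. Condition (R) implies (A). Designs (i) and (ii) satisfy (R) with probability tending to one. Design (iii) satisfies (A). For design (iii), the nuclear-norm estimator with penalty $\beta$ as in \eqref{eq:tuning}, truncated to rank $r$, has the accuracy required in (P).
\end{lemma}
\begin{proof}
\emph{Condition (R).} Take $\Sigma(W)=\|\cA W\|^2/n$. Let $u$ be a unit vector, real if $\HH$ is real. The projection of $uu^*$ onto $\HH$ has rank at most two, so $u^*(\cA^*w)u$ is Gaussian with variance at most $\kappa n$. A $1/4$-net of the sphere gives $\EE\|\cA^*w\|\le C\sqrt{mn}$.

\emph{Design (i).} The matrix deviation inequality \cite[Theorem 9.1.1]{V18} states that a matrix $A$ with $n$ independent isotropic sub-Gaussian rows satisfies
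\[
\EE\sup_{x\in\mathcal S}\big|\|Ax\|-\sqrt n\|x\|\big|\le C\,\EE\sup_{x\in\mathcal S}|\langle g,x\rangle|
\]
for every set $\mathcal S$. Apply it, after whitening, to the matrices of rank at most $r'$ and unit Frobenius norm. The right side is at most $C\sqrt{r'm}$. Choose $r\ll r'\ll n/m$.

\emph{Design (ii).} By \cite[Theorem 2.1]{Liu}, if $n=Kr'm\log^6m$, then $n^{-1/2}\cA$ has restricted isometry constant at most $1/2$ on matrices of rank $r'$, with probability tending to one as $K\to\infty$. Let $r'/r$ grow slowly.

\emph{Design (iii).} Take $\Sigma(W)=\EE\langle X,W\rangle^2$. The Gaussian moment formulas give $\Sigma(W)\ge c\|W\|_\F^2$ on $\HH$, and $\Sigma(W)\le C\|W\|_\F^2$ for bounded rank. Rudelson's inequality \cite[Theorem 5.48]{V12} states that i.i.d.\ vectors $z_j\in\RR^k$ with second moment $\Sigma'$ satisfy
\[
\EE\Big\|\frac1n\sum_jz_jz_j^\top-\Sigma'\Big\|\le\max\big(\|\Sigma'\|^{1/2}\epsilon,\epsilon^2\big),\qquad\epsilon^2=\frac{C\log\min(n,k)}n\,\EE\max_j\|z_j\|^2 .
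\]
Let $z_j$ be the projection of $X_j$ onto $T(P')$. Then $\|z_j\|^2\le2\|X_jP'\|_\F^2$, so $\EE\max_j\|z_j\|^2\le C(m+\log n)\log n$. Thus $\epsilon\to0$ when $n\gg m\log^2m$.

The variables $u^*X_ju$ are sub-exponential with bounded norm. Given $w$, Bernstein's inequality and a net bound the expectation of $\|\cA^*w\|$ by $C(\sqrt m\|w\|+m\|w\|_\infty+|\sum_jw_j|)$. This has mean at most $C\sqrt{mn}$, so (A) holds.

It remains to treat the pilot. With probability tending to one, $\beta\ge2\sigma\|\cA^*w\|/n$. The standard argument \cite{NW} then shows that the error $V$ of the nuclear-norm estimator satisfies
\[
\|V\|_\star\le C\sqrt r\|V\|_\F,\qquad\|\cA V\|^2/n\le C\beta\sqrt r\|V\|_\F .
\]
Mendelson's small-ball inequality \cite[Proposition 5.1]{Tro} states that, for any set $\mathcal S$ and any $\xi,t>0$, with probability at least $1-e^{-t^2/2}$,
\[
\inf_{V\in\mathcal S}\|\cA V\|\ge\xi\sqrt n\inf_{V\in\mathcal S}\PP\big(|\langle X,V\rangle|\ge2\xi\big)-\frac2{\sqrt n}\,\EE\sup_{V\in\mathcal S}\sum_j\varepsilon_j\langle X_j,V\rangle-\xi t .
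\]
Here the $\varepsilon_j$ are random signs. Take $\mathcal S=\{V\in\HH:\|V\|_\F=1,\ \|V\|_\star\le C\sqrt r\}$. For small $\xi$ the probability is at least $c$, by the Paley--Zygmund inequality and the equivalence of moments of Gaussian quadratic polynomials. The second term is at most $C\sqrt{rm}$, by (A). Taking $t=n^{1/4}$ gives $\|\cA V\|\ge c\sqrt n$ on $\mathcal S$. Hence the error is $O_P(\beta)$ in Frobenius norm, which is $o_P(\min(\lambda_r,\sigma))$. Truncation at most doubles it.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BDW} Z. Bao, X. Ding and K. Wang. Singular vector and singular subspace distribution for the matrix denoising model. \emph{Ann. Statist.} 49, 2021.
\bibitem{BW} D. Bates and D. Watts. Relative curvature measures of nonlinearity. \emph{J. R. Stat. Soc. B} 42, 1980.
\bibitem{CG} T. T. Cai and Z. Guo. Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. \emph{Ann. Statist.} 45, 2017.
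\bibitem{CLR} T. T. Cai, T. Liang and A. Rakhlin. Geometric inference for general high-dimensional linear inverse problems. \emph{Ann. Statist.} 44, 2016.
\bibitem{CEGN} A. Carpentier, J. Eisert, D. Gross and R. Nickl. Uncertainty quantification for matrix compressed sensing and quantum tomography problems. \emph{High Dimensional Probability VIII}, 2019.
\bibitem{CK} A. Carpentier and A. K. H. Kim. An iterative hard thresholding estimator for low rank matrix recovery with explicit limiting distribution. arXiv:1502.04654.
\bibitem{CCF} Y. Chen, C. Cheng and J. Fan. Asymmetry helps: eigenvalue and eigenvector analyses of asymmetrically perturbed low-rank matrices. \emph{Ann. Statist.} 49, 2021.
\bibitem{CFMY} Y. Chen, J. Fan, C. Ma and Y. Yan. Inference and uncertainty quantification for noisy matrix completion. \emph{Proc. Natl. Acad. Sci.} 116, 2019.
\bibitem{CHLZ} V. Chernozhukov, C. Hansen, Y. Liao and Y. Zhu. Inference for low-rank models. \emph{Ann. Statist.} 51, 2023.
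\bibitem{Haj} B. Hajek. Mean stochastic comparison of diffusions. \emph{Z. Wahrsch. Verw. Gebiete} 68, 1985.
\bibitem{HG} C. Huang and Y. Gu. From good starts to optimal inference: generalized latent factor models with missingness and implicit regularization. arXiv:2609.11740.
\bibitem{JM} A. Javanmard and A. Montanari. Debiasing the lasso: optimal sample size for Gaussian designs. \emph{Ann. Statist.} 46, 2018.
\bibitem{Kol} A. N. Kolmogorov. Unbiased estimates. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 14, 1950.
\bibitem{KL} V. Koltchinskii and K. Lounici. Normal approximation and concentration of spectral projectors of sample covariance. \emph{Ann. Statist.} 45, 2017.
\bibitem{KZ} V. Koltchinskii and M. Zhilova. Efficient estimation of smooth functionals in Gaussian shift models. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57, 2021.
\bibitem{Liu} Y.-K. Liu. Universal low-rank matrix recovery from Pauli measurements. \emph{NIPS}, 2011. arXiv:1103.2816.
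\bibitem{NW} S. Negahban and M. Wainwright. Estimation of (near) low-rank matrices with noise and high-dimensional scaling. \emph{Ann. Statist.} 39, 2011.
\bibitem{NS} S. Novick and L. Stefanski. Corrected score estimation via complex variable simulation extrapolation. \emph{J. Amer. Statist. Assoc.} 97, 2002.
\bibitem{Ste} L. Stefanski. Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. \emph{Comm. Statist. Theory Methods} 18, 1989.
\bibitem{Tro} J. Tropp. Convex recovery of a structured signal from independent random linear measurements. In \emph{Sampling Theory, a Renaissance}, Birkh\"auser, 2015.
\bibitem{V12} R. Vershynin. Introduction to the non-asymptotic analysis of random matrices. In \emph{Compressed Sensing}, Cambridge University Press, 2012.
\bibitem{V18} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
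\bibitem{WCXY} X. Wu, J.-F. Cai, Z. Xu and Z. Yang. Rank-optimal sample complexity of Riemannian Gauss--Newton for low-rank matrix recovery. arXiv:2611.01542.
\bibitem{Xia} D. Xia. Confidence region of singular subspaces for low-rank matrix regression. arXiv:1805.09871.
\bibitem{Xia21} D. Xia. Normal approximation and confidence region of singular subspaces. \emph{Electron. J. Stat.} 15, 2021.
\bibitem{XY} D. Xia and M. Yuan. Statistical inferences of linear forms for noisy matrix completion. \emph{J. R. Stat. Soc. B} 83, 2021.
\bibitem{XZZ} D. Xia, A. R. Zhang and Y. Zhou. Inference for low-rank tensors---no need to debias. \emph{Ann. Statist.} 50, 2022.
\bibitem{ZL} H. Zou and R. Li. One-step sparse estimates in nonconcave penalized likelihood models. \emph{Ann. Statist.} 36, 2008.
\end{thebibliography}
\end{document}
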